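# Universality for planar symplectic and normal matrix ensembles with general potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove universality of the local correlations of planar symplectic ensembles for general potentials: in the bulk and at the edge, on and off the real axis, and near cusps and double points of the droplet. The potential needs to be $C^2$ only near the point considered. We also prove universality of the chiral and Mittag-Leffler limits at singularities of the weight. For random normal matrices, the method gives soft edge universality without analyticity, and it proves the conjecture of Ameur, Kang, Makarov and Wennman on singular boundary points.

## 1. Introduction

Write $\zeta=x+iy$, $dA=dx\,dy/\pi$, $\Delta=\partial\bar\partial$ and $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$. Discs are denoted $D(a,r)$, and $D_r=D(0,r)$.

Let $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous and finite on an open set, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. The *droplet* $S$ is the support of the probability measure $\sigma$ that minimises $\iint\log|z-u|^{-1}d\sigma\,d\sigma+\int Q\,d\sigma$. We always assume:

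**(H1)** $Q$ is Hölder continuous in a neighbourhood of $S$.

Let $w=e^{-nQ}$, with $n$ large. The *normal matrix ensemble* consists of $n$ points with density proportional to $\prod_{j<l}|z_j-z_l|^2\prod_j w(z_j)$. If $n=2N$ and $Q(\bar z)=Q(z)$, the *symplectic ensemble* consists of $N$ points in the upper half-plane with density proportional to
$$\prod_{j<l}|z_j-z_l|^2|z_j-\bar z_l|^2\prod_j|z_j-\bar z_j|^2w(z_j).\tag{1.1}$$
We rescale by $z=p_n+r_n\zeta$. The $k$-point correlation function of the rescaled points, with respect to $dA$, is denoted $R_{n,k}$.

### 1.1 Previous results

**Symplectic ensembles.** Mehta [M] and Kanzieper [K] found the limit at the origin for $Q=|z|^2$. Akemann, Ebke and Parra [AEP] showed that this limit and its chiral analogue persist in the one-parameter elliptic families. They expected both to hold for general weights.

Later work covers the real edge [ABK], the elliptic ensemble along the whole real axis [BE], and other solvable models; see [BES, BF]. Most recently, Atacan, Aygün and Lee [AAL] treated products of induced Ginibre matrices, both on and off the real axis. These proofs use explicit skew-orthogonal polynomials. To my knowledge, universality for general potentials was not known in any regime.

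**Normal matrices.** Bulk universality is in [Be, AHM]. Edge universality was proved by Hedenmalm and Wennman [HW], and extended to droplets with several components by Cronvall and Wennman [CW]. Both works assume a real-analytic potential and real-analytic boundary curves.

Near cusps and double points, Ameur, Kang, Makarov and Wennman [AKMW] obtained nontrivial subsequential limits. They conjectured the form of these limits after their Theorem 4. For the related almost Hermitian regime see [A].

### 1.2 Results

A *slab* is a set $\Omega=\{\operatorname{Re}(\bar\omega\zeta)\in I\}$, where $|\omega|=1$ and $I$ is a nonempty open interval. Thus a slab is the plane, a half-plane or a strip. Our local hypothesis is the following, where $n$ may run through any subsequence.

**(H2)** We have $p_n\to p$, $Q$ is $C^2$ near $p$, $\Delta Q(p)>0$ and $r_n=(n\Delta Q(p))^{-1/2}$. The sets $S_n=(S-p_n)/r_n$ satisfy $1_{S_n}\to1_\Omega$ in $L^1_{\rm loc}$ for some slab $\Omega$.

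With $c=(2/\pi)^{1/4}$, define
$$\beta_t(\zeta)=c\,e^{2t\zeta-\zeta^2/2-t^2},\qquad K_\Omega(\zeta,\eta)=\int_I\beta_t(\bar\omega\zeta)\overline{\beta_t(\bar\omega\eta)}\,dt .$$
For the plane, $K_\Omega=e^{\zeta\bar\eta}$. For the half-plane $\{x<0\}$, $K_\Omega=\frac12e^{\zeta\bar\eta}\operatorname{erfc}((\zeta+\bar\eta)/\sqrt2)$.

A slab that is invariant under conjugation is either $\{x\in I\}$ or $\{|y|<T\}$ with $T<\infty$. In these two cases define, respectively,
$$\kappa_\Omega(\zeta,\eta)=\frac12\iint_{I^2}\operatorname{sgn}(t-s)\beta_t(\zeta)\beta_s(\eta)\,dt\,ds,\tag{1.2}$$
$$\kappa_\Omega(\zeta,\eta)=\frac{e^{(\zeta^2+\eta^2)/2}}{\sqrt{2\pi}}\int_{-T}^Te^{-2t^2}\frac{\sin 2t(\zeta-\eta)}{t}\,dt.\tag{1.3}$$
Finally, with $(u_1,\dots,u_{2k})=(z_1,\bar z_1,\dots,z_k,\bar z_k)$, put
$$\mathcal P_k[\kappa;w](z_1,\dots,z_k)=\operatorname{Pf}[\kappa(u_i,u_j)]_{i,j=1}^{2k}\prod_{j=1}^k(\bar z_j-z_j)w(z_j).$$
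The limits in the following theorems hold locally uniformly, for every $k$.

**Theorem 1 (symplectic ensembles).** *Assume (H1) and (H2).*

*(a) If $\operatorname{Im}p_n/r_n\to+\infty$, however slowly, then*
$$R_{n,k}\to\det[K_\Omega(\zeta_i,\zeta_j)]_{i,j=1}^k\prod_je^{-|\zeta_j|^2}.\tag{1.4}$$

*(b) If $p_n$ is real, then $R_{n,k}\to\mathcal P_k[\kappa_\Omega;e^{-|\zeta|^2}]$.*

In (b), $\Omega$ is invariant under conjugation because $S$ is. The case of bounded $\operatorname{Im}p_n/r_n$ reduces to (b) by translation along subsequences.

**Theorem 2 (normal matrices).** *Under (H1) and (H2), the normal matrix ensemble satisfies (1.4).*

Hypothesis (H2) covers the following situations.

- **Bulk.** Let $p_n=p$ be an interior point of $S$, or just a Lebesgue density point. Then $\Omega=\mathbb C$, and (1.2) is the kernel $\sqrt{\pi/2}\,e^{(\zeta^2+\eta^2)/2}\operatorname{erf}((\zeta-\eta)/\sqrt2)$ of [M, K, AEP].
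- **Edge.** Let $p_n=p$, and suppose that $S$ is locally one side of a $C^1$ arc through $p$. Then $\Omega$ is a half-plane. Nothing is required of the rest of $\partial S$.
- **Cusps and double points.** At the moving points of [AKMW], the rescaled droplet tends to a strip. Theorem 2 proves their conjecture, for every width of the strip. For a cusp along the real axis, the symplectic limit is (1.3), which is the weakly non-Hermitian kernel of [K].

Suppose $Q$ is real-analytic and $\Delta Q(p)>0$. By Sakai's theorem (see [AKMW, §1.4]), $S$ is near a boundary point $p$ either one side of an arc or the region between two tangent arcs. Every sequence $p_n\to p$ therefore has a subsequence along which either $1_{S_n}\to0$ or (H2) holds. So for such $Q$, the theorems determine every scaling limit in which the droplet does not disappear.

**Theorem 3 (singular weights).** *Assume (H1), $Q(\bar z)=Q(z)$ and $0\in\operatorname{int}S$. Suppose that*
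$$Q(z)=a|z|^\lambda+2\operatorname{Re}H(z)+o(|z|^\lambda)\qquad(z\to0),$$
*where $a,\lambda>0$ and $H$ is a real polynomial. Let $\rho>0$ be continuous on $(0,\infty)$, with $\int_0^1\rho(r)r\,dr<\infty$ and $C^{-1}r^{-\alpha}\le\rho(r)\le Cr^\alpha$ for $r\ge1$.*

*Take $p_n=0$, $r_n=n^{-1/\lambda}$ and $w=\rho(|z|/r_n)e^{-nQ}$ in (1.1). Put $w_\infty=\rho(|\zeta|)e^{-a|\zeta|^\lambda}$ and $\mu_j=\int|\zeta|^{2j}w_\infty\,dA$. Then $R_{n,k}\to\mathcal P_k[\kappa;w_\infty]$, where*
$$\kappa(\zeta,\eta)=\sum_{0\le j\le l}\frac{\zeta^{2l+1}\eta^{2j}-\zeta^{2j}\eta^{2l+1}}{\mu_{2l+1}}\prod_{i=j}^{l-1}\frac{\mu_{2i+2}}{\mu_{2i+1}}.\tag{1.5}$$

The choice $\lambda=1$, $a=2$, $\rho(r)=r^\nu K_\nu(2r)e^{2r}$ gives the chiral universality expected in [AEP]. A power $\rho$ gives the Mittag-Leffler limits.

We do not obtain rates of convergence, and we do not treat hard walls.

### 1.3 Method and credit

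We pass the reproducing identity of the kernel to the limit and solve the limiting equation.

At the edge, this requires polynomials that peak near a boundary point. We obtain them from Hörmander's theorem, with the obstacle function as the weight. This weight is harmonic outside the droplet, so the estimate loses a power of $|\zeta|$. The loss is harmless because our test functions decay faster than every power.

In the symplectic case, compactness comes from a positivity property of the kernel. The limiting equation has finitely many spurious solutions. Antisymmetry removes them in the real bulk, and probabilistic arguments remove them elsewhere.

The use of Bernstein–Walsh bounds together with a Paley–Wiener argument (Lemmas 7 and 8) follows [AKM, CW]. Lemma 10 adapts Thoma's isotropic averaging [T]. Formula (4.2) is known; see [AB].

## 2. Weighted polynomials at the microscopic scale

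By [ST, Theorem I.1.3], the function $\check Q(z)=\mathrm{const}+\int\log|z-u|^2d\sigma(u)$, with a suitable constant, satisfies $\check Q\le Q$ outside a polar set and $\check Q\ge Q$ on $S$. By (H1) and the sub-mean inequality, $\check Q\le Q$ everywhere near $S$. Hence $\check Q=Q$ on $S$, and $\check Q$ is continuous by the continuity principle for potentials.

Under (H2) put
$$h_n(\zeta)=n\big(\tfrac12Q(p_n)+\partial Q(p_n)r_n\zeta+\tfrac12\partial^2Q(p_n)r_n^2\zeta^2\big).$$
In Theorem 3 put $h_n(\zeta)=nH(r_n\zeta)$. With $z=p_n+r_n\zeta$, define
$$V_n=nQ(z)-2\operatorname{Re}h_n,\qquad U_n=n\check Q(z)-2\operatorname{Re}h_n,\qquad w_n=w(z)e^{2\operatorname{Re}h_n}.$$
Let $\mathcal E_n=\{qe^{-h_n}:q\text{ a polynomial},\ \deg q<n\}$.

We have $U_n\le V_n$ a.e., with equality on $S_n$. The Riesz measure $\sigma_n=\Delta U_n\,dA$ is supported on $S_n$.

Under (H2), $w_n=e^{-V_n}$, and we put $w_\infty=e^{-|\zeta|^2}$. We also fix $\delta>0$ such that the second derivatives of $V_n$ are uniformly bounded on $D_{2\delta\sqrt n}$. Constants $C,M$ never depend on $n$.

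**Lemma 4.** *Under (H2), locally uniformly,*
$$V_n\to|\zeta|^2,\qquad U_n\to U:=|\zeta|^2-2\operatorname{dist}(\zeta,\Omega)^2.$$

*Proof.* The first limit is Taylor's formula.

Note that $p\in S$. For $z\in S$ near $p$, the mean of $\check Q-\check Q(z)$ on $\partial D(z,2r)$ is at most that of $Q-Q(z)$, which is $O(r^2)$. Jensen's formula gives $\sigma(D(z,r))\le Cr^2$. So $\sigma$ has bounded density near $p$, and $u=Q-\check Q$ lies in $W^{2,2}$ there. The second derivatives of $u$ vanish a.e. on $\{u=0\}$, so $\Delta u=1_{S^c}\Delta Q$ near $p$.

On each fixed disc, $u_n=V_n-U_n$ is therefore nonnegative, and $\Delta u_n\to1_{\Omega^c}$ boundedly and in $L^1$. Every point of $\Omega$ is a limit of zeros of $u_n$. Subtracting the potential of $\Delta u_n$ on a large disc and using Harnack's inequality, we see that $(u_n)$ is precompact for locally uniform convergence.

If $u_\infty$ is a limit point, then $u_\infty-2\operatorname{dist}(\cdot,\Omega)^2$ is harmonic on $\mathbb C$ and vanishes on $\Omega$. It is therefore zero. ∎

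In Theorem 3, $U_n=V_n$ on any fixed disc for large $n$, and both tend to $U:=a|\zeta|^\lambda$. So in both settings $U_n\to U$ locally uniformly, and $\Delta U$ has infinite mass. The next two statements apply to both settings.

**Lemma 5.** *For each $m>0$ and large $n$ there is a continuous function $g_n$, harmonic off $S_n$, such that $U_n-g_n$ is subharmonic and $|g_n-m\log\langle\zeta\rangle^2|\le C_m$.*

*Proof.* Since $\sigma_n\to\Delta U\,dA$ vaguely, there is $R$ with $\sigma_n(D_R)\ge m$ for large $n$. Put
$$g_n(\zeta)=\frac m{\sigma_n(D_R)}\int_{D_R}\log|\zeta-\eta|^2d\sigma_n(\eta).$$
Both $g_n$ and $U_n-g_n$ are subharmonic. Their sum is continuous, so both are continuous.

The estimate is clear except for the lower bound on $D_{2R}$. By Jensen's formula, $\int\log^+|\zeta-\eta|^{-2}d\sigma_n(\eta)$ equals the mean of $U_n-U_n(\zeta)$ on $\partial D(\zeta,1)$. This is uniformly bounded for $\zeta\in D_{2R}$, which gives the lower bound. ∎

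Call an entire function $f$ a *test function* if $\int|f|^2\langle\zeta\rangle^{2m}e^{-U}dA<\infty$ for all $m$.

**Proposition 6.** *Fix $\eta\in\mathbb C$. Let $G_n\to G$ locally uniformly, where the $G_n$ are continuous and*
$$\sup_n\int|G_n|^2\langle\zeta\rangle^{-2M}w_n\,dA<\infty.$$
*Suppose that $\int G_n\bar f\,w_n\,dA=\overline{f(\eta)}$ for all $f\in\mathcal E_n$. Then $\int G\bar f\,w_\infty\,dA=\overline{f(\eta)}$ for every test function $f$.*

*Proof.* We use Hörmander's theorem [Hö, Theorem 4.4.2]. It states that if $\varphi$ is any subharmonic function on $\mathbb C$ and $g\in L^2(e^{-\varphi})$, then $\bar\partial v=g$ has a solution with
$$\int|v|^2\langle\zeta\rangle^{-4}e^{-\varphi}dA\le\int|g|^2e^{-\varphi}dA .$$

Fix a test function $f$ and $m>0$. Let $s_n\to\infty$ so slowly that $|U_n-U|\le1$ on $D_{s_n+1}$. Choose cutoffs $\chi_n$ supported in that disc, equal to $1$ on $D_{s_n}$, with uniformly bounded gradients.

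Take $g_n$ from Lemma 5 with exponent $m+2$, and let $\varphi=U_n-g_n$. We obtain $v_n$ with $\bar\partial v_n=f\bar\partial\chi_n$ and
$$\int|v_n|^2\langle\zeta\rangle^{2m}e^{-U_n}dA\le C\int_{|\zeta|\ge s_n}|f|^2\langle\zeta\rangle^{2m+4}e^{-U}dA\longrightarrow0.$$
Thus $f_n=\chi_nf-v_n$ is entire, $f_n\to f$ locally uniformly, and
$$\sup_n\int|f_n|^2\langle\zeta\rangle^{2m}e^{-U_n}dA<\infty .$$
Since $\check Q(z)=\log|z|^2+O(1)$ at infinity, $f_ne^{h_n}$ is a polynomial of degree at most $n-2$. So $f_n\in\mathcal E_n$, and $\int G_n\bar f_nw_n\,dA=\overline{f_n(\eta)}$.

Outside $D_1$ we have $w_n\le C\langle\zeta\rangle^\alpha e^{-U_n}$ a.e., with $\alpha=0$ under (H2). Take $m=M+\alpha+1$. By Cauchy–Schwarz, the integral of $|G_nf_n|w_n$ over $|\zeta|>R$ is $O(1/R)$, uniformly in $n$. Let $n\to\infty$ and then $R\to\infty$. ∎

We also need a sub-mean inequality. Let $Y$ be a nonzero real affine function of $y$, let $\log F$ be subharmonic, and let $V$ be within a constant of a harmonic function on $D(\zeta_0,s)$. Then
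$$\big(Y(\zeta_0)^2+s^2|\nabla Y|^2\big)F(\zeta_0)e^{-V(\zeta_0)}\le Cs^{-2}\int_{D(\zeta_0,s)}Y^2Fe^{-V}dA.\tag{2.1}$$
Indeed, $\int_{D_1}\log(a+a'y)^2dA$ is bounded below for $a^2+a'^2=1$. By scaling, the mean of $\log Y^2$ on $D(\zeta_0,s)$ is at least $\log(Y(\zeta_0)^2+s^2|\nabla Y|^2)-C$. Add the sub-mean inequality for $\log F$ and apply Jensen's inequality.

**Lemma 7.** *Assume (H2). Let $F_n$ be a finite sum of terms $|f|^2$ with $f\in\mathcal E_n$. Let $Y_n=a_n+a_n'y$ be real, with $a_n^2+a_n'^2=1$. If*
$$\sup_n\int Y_n^2F_ne^{-V_n}\langle\zeta\rangle^{-3}dA<\infty,$$
*then $F_n\le C\langle\zeta\rangle^{2M}e^{U_n}$ on $\mathbb C$, for some $C$ and $M$.*

*Proof.* Let $\theta$ be the Hölder exponent in (H1). For $\zeta_0\in S_n$ put $s=\langle\zeta_0\rangle^{-2/\theta}$. On $D(\zeta_0,s)$, the function $V_n$ is within $C$ of a harmonic function. This follows from Taylor's formula if $|\zeta_0|\le\delta\sqrt n$, and from (H1) otherwise.

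Also $Y_n(\zeta_0)^2+a_n'^2\ge\frac12\langle\zeta_0\rangle^{-2}$. So (2.1) gives the claimed bound on $S_n$, where $U_n=V_n$.

Take $g_n$ from Lemma 5 with $m=M$. The function $\log F_n-U_n-g_n$ is upper semicontinuous, subharmonic off $S_n$, at most $C$ on $S_n$, and tends to $-\infty$ at infinity. By the maximum principle it is at most $C$ everywhere. ∎

## 3. Fourier analysis on a slab, and proof of Theorem 2

In this section $U$ is as in Lemma 4. Call an entire function $G$ *tempered* if $|G|\le C\langle\zeta\rangle^Me^{U/2}$ for some $C,M$.

Let $\Omega=\{x\in I\}$, and write $Bg=\int g(t)\beta_t\,dt$ for the Bargmann transform. We have
$$\beta_t(\zeta)e^{-|\zeta|^2/2}=c\,e^{-ixy}e^{2ity-(x-t)^2}.\tag{3.1}$$
For $\phi\in C_c^\infty(\mathbb R)$ and every $j$, integration by parts gives
$$|B\phi(\zeta)|e^{-|\zeta|^2/2}\le C_j\langle y\rangle^{-j}\langle x\rangle^je^{-\operatorname{dist}(x,\operatorname{supp}\phi)^2}.$$
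If $\operatorname{supp}\phi\subset I$, then $\operatorname{dist}(x,\operatorname{supp}\phi)^2-\operatorname{dist}(x,I)^2\ge\epsilon|x|-C$ for some $\epsilon>0$. Hence **$B\phi$ is a test function for every $\phi\in C_c^\infty(I)$.**

**Lemma 8.** *For tempered $G$, the formula*
$$\langle\hat G,\phi\rangle=\int G(\zeta)B\phi(\bar\zeta)e^{-|\zeta|^2}dA$$
*defines a distribution on $\mathbb R$. It is supported in $\bar I$ and determines $G$. If $G\in L^2(e^{-|\zeta|^2})$, then $\hat G\in L^2_{\rm loc}$.*

*If $g$ is supported in $\bar I$, and is either a bounded function or a compactly supported distribution, then $Bg$ is tempered and $\widehat{Bg}=g$.*

*Proof.* The function $\tilde G=Ge^{\zeta^2/2}$ satisfies $|\tilde G|\le C\langle\zeta\rangle^Me^{x^2-\operatorname{dist}(x,I)^2}$. For $\psi\in C_c^\infty(\mathbb R)$ put
$$\langle\gamma,\psi\rangle=\frac1\pi\int\tilde G(x+iy)\int\psi(t)e^{-2t(x+iy)}dt\,dy .$$
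By Cauchy's theorem this does not depend on $x$. Thus $e^{2tx}\gamma$ is the Fourier transform of $y\mapsto\tilde G(x+iy)$.

If $\operatorname{supp}\psi$ lies to the right of $\bar I$, the integral decays exponentially as $x\to+\infty$, so it is zero. The same holds on the left. Hence $\operatorname{supp}\gamma\subset\bar I$.

Now take $\psi=\phi\, e^{4tx-t^2}$, multiply by $ce^{-2x^2}$ and integrate in $x$. This gives $\hat G=c^{-1}e^{t^2}\gamma$.

That $Bg$ is tempered follows from (3.1) for bounded $g$, and from the Paley–Wiener–Schwartz bound for distributions. The other assertions follow from Fourier inversion and Plancherel's theorem on vertical lines. ∎

**Corollary 9.** *Let $\Omega$ be any slab. Suppose that $G\in L^2(e^{-|\zeta|^2})$ is tempered, and that $\int G\bar fe^{-|\zeta|^2}dA=\overline{f(\eta)}$ for all test functions $f$. Then $G=K_\Omega(\cdot,\eta)$.*

*Proof.* Rotate so that $\omega=1$. Taking $f=B\phi$ shows that $\hat G(t)=\beta_t(\bar\eta)$ on $I$. Since $\hat G$ is a function supported in $\bar I$, we get $\hat G=1_I\beta_t(\bar\eta)$. ∎

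**Proof of Theorem 2.** Let $K_n$ be the reproducing kernel of $\mathcal E_n\subset L^2(w_n\,dA)$. Then $R_{n,k}=\det[K_n(\zeta_i,\zeta_j)]\prod_j w_n(\zeta_j)$.

By (2.1) with $Y=1$, the kernels $K_n$ are locally uniformly bounded. Let $K$ be a subsequential limit, and fix $\eta$. We have
$$\int|K_n(\cdot,\eta)|^2w_n\,dA=K_n(\eta,\eta)\le C.$$
So $K(\cdot,\eta)$ lies in $L^2(e^{-|\zeta|^2})$ by Fatou's lemma, and it is tempered by Lemma 7. It reproduces test functions by Proposition 6. Corollary 9 gives $K=K_\Omega$. ∎

## 4. A priori bounds for the symplectic ensemble

### 4.1 A positive kernel

We use the exact Pfaffian structure; see [K] and [AEP, §2], with the measure $\frac12w\,dA$. There is an antisymmetric polynomial $\varkappa(z,v)$, of degree less than $n$ in each variable, such that the correlation functions of (1.1) are $\mathcal P_k[\varkappa;w]$ and
$$\int_{\mathbb C}(\bar z-z)\varkappa(z,\bar v)\overline{q(z)}\,w(z)\,dA(z)=\overline{q(v)}\qquad(\deg q<n).\tag{4.1}$$

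Let $\chi(z)=\prod_{j=1}^{N-1}(z-z_j)(z-\bar z_j)$, where the $z_j$ form the $(N-1)$-point ensemble with the same weight. Directly from (1.1), the one-point function is $c_N|z-\bar z|^2w(z)\,\mathbb E|\chi(z)|^2$ with $c_N>0$. Comparing with $\mathcal P_1$ and polarising gives
$$\varkappa(z,\bar v)=(z-\bar v)\mathcal L(z,v),\qquad\mathcal L(z,v)=c_N\,\mathbb E\big[\chi(z)\overline{\chi(v)}\big].\tag{4.2}$$
The kernel $\mathcal L$ is positive semidefinite, and $\mathcal L(\bar z,\bar z)=\mathcal L(z,z)$.

Put $\tau_n=\operatorname{Im}p_n/r_n$. With $z=p_n+r_n\zeta$ and $v=p_n+r_n\eta$, define
$$L_n(\zeta,\eta)=4r_n^4\,\mathcal L(z,v)\,e^{-h_n(\zeta)-\overline{h_n(\eta)}},\qquad G_n(\zeta,\eta)=(\tau_n+y)\Big(\tau_n+\frac{\zeta-\bar\eta}{2i}\Big)L_n(\zeta,\eta).$$
Then $L_n(\zeta,\zeta)$ is a finite sum of terms $|f|^2$ with $f\in\mathcal E_n$. Moreover,
$$R_{n,1}=(\tau_n+y)^2L_n(\zeta,\zeta)w_n,\qquad\int G_n(\cdot,\eta)\bar f\,w_n\,dA=\overline{f(\eta)}\quad(f\in\mathcal E_n).\tag{4.3}$$
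We use the first formula to extend $R_{n,1}$ to all of $\mathbb C$.

### 4.2 Overcrowding

In the next lemma, (1.1) is normalised to a probability density $P$ on $\mathbb C^N$. This reflects each point independently with probability $\frac12$, and divides the $k$-point function by $2^k$.

**Lemma 10.** *Let $a\in\mathbb C$ and $\lambda,C_0>0$. Suppose there is a harmonic function $h$ on $\mathbb C$ such that $\tilde w=we^{h}$ satisfies*
$$\int_{D(a,r)}\tilde w\,dA\le e^{C_0r^\lambda},\qquad\tilde w\ge e^{-C_0r^\lambda}\ \text{ on }\ 2r<|z-a|<5r,$$
*whenever $r\ge1$ and $C_0r^\lambda\le N$. Let $X_r$ be the number of points in $D(a,r)$. Then there is $C_1=C_1(C_0,\lambda)$ such that*
$$\mathbb P(X_r\ge k)\le2^{1-k}\qquad\text{for all } r\ge1\text{ and all integers }k\ge C_1r^\lambda.$$

*Proof.* Take $C_1\ge C_0$. We may assume $k\le N$. Fix a set $J$ of $k$ indices and a configuration $z$ with $P(z)>0$ and $z_j\in D(a,r)$ for $j\in J$. Let $v_j$, $j\in J$, be independent and uniform on the annulus $3r<|v|<4r$. Put $v_j=0$ for $j\notin J$.

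We compare $\mathbb E_v\log P(z+v)$ with $\log P(z)$, factor by factor.

- For distinct $j,l\in J$ we have $|z_j-z_l|<2r$, while the mean of $\log|z_j+v_j-z_l-v_l|$ is at least $\log3r$.
- The logarithm of every other pair factor is subharmonic in each variable, so its mean does not decrease.
- The mean of $\log|y+s\sin\vartheta|$ over $\vartheta$ equals $\log(s/2)$ if $|y|\le s$, and $\log\frac12(|y|+\sqrt{y^2-s^2})$ otherwise. In both cases it is at least $\log(|y|/2)$.
- The mean of $h(z_j+v_j)$ is $h(z_j)$, and $\tilde w(z_j+v_j)\ge e^{-C_0r^\lambda}$ for $j\in J$.

Jensen's inequality now gives
$$P(z)\le(2/3)^{k(k-1)}4^ke^{C_0kr^\lambda}\prod_{j\in J}\tilde w(z_j)\;\mathbb E_vP(z+v).$$

Let $q=\lceil5^\lambda\rceil$. The displacement does not change $X_{5r}$. Integrate over the configurations above that have $X_{5r}<qk$, and substitute $z'=z+v$. Since $\mathbb E_v(\tilde w1_{D(a,r)})(z_j'-v_j)\le e^{C_0r^\lambda}$, we get
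$$\mathbb P\big(z_J\subset D(a,r),\,X_{5r}<qk\big)\le\epsilon\,\mathbb P\big(z_J\subset D(a,5r),\,X_{5r}<qk\big),$$
where $\epsilon=(2/3)^{k(k-1)}4^ke^{2C_0kr^\lambda}$.

Sum over $J$. Each configuration is counted at most $2^{qk}$ times on the right. If $C_1$ is large, then $\epsilon2^{qk}\le2^{-k}$. Hence
$$\mathbb P(X_r\ge k)\le2^{-k}+\mathbb P(X_{5r}\ge qk).$$
Since $qk\ge C_1(5r)^\lambda$, we can iterate until the number of points required exceeds $N$. Summing gives the claim. ∎

Assume (H2). Apply the lemma to the points $z_j/r_n$, with $\lambda=2$ and centre $p_n/r_n+\zeta_0$, where $|\zeta_0|\le\delta\sqrt n$. For $h$ take the first-order Taylor polynomial of $nQ(r_n\,\cdot)$ at the centre. If $C_0$ is large, then $C_0r^2\le N$ forces $5r\le\delta\sqrt n$, and the hypotheses hold.

The first two moments of $X_r$ then give, for $r\ge1$ and $|\zeta_0|,|\zeta_1|\le\delta\sqrt n$,
$$\int_{D(\zeta_0,r)}R_{n,1}\le Cr^2,\qquad\int_{D(\zeta_0,1)\times D(\zeta_1,1)}R_{n,2}\le C.\tag{4.4}$$
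By (2.1) and (4.3),
$$\big(1+(\tau_n+y)^2\big)L_n(\zeta,\zeta)e^{-V_n}\le C\qquad(|\zeta|\le\delta\sqrt n).\tag{4.5}$$
Also, (4.4) bounds $\int R_{n,1}\langle\zeta\rangle^{-3}dA$. So Lemma 7, with $Y_n=(\tau_n+y)/\langle\tau_n\rangle$, gives
$$\langle\tau_n\rangle^2L_n(\zeta,\zeta)\le C\langle\zeta\rangle^{2M}e^{U_n}\qquad(\zeta\in\mathbb C).\tag{4.6}$$

By positivity, $|L_n(\zeta,\eta)|^2\le L_n(\zeta,\zeta)L_n(\eta,\eta)$. Thus (4.6) has three consequences:

- the kernels $\langle\tau_n\rangle^2L_n$ form a normal family;
- their limits are tempered in $\zeta$;
- $G_n(\cdot,\eta)$ satisfies the integral bound in Proposition 6.

To prove Theorem 1, it remains to identify the subsequential limits.

## 5. Proof of Theorem 1(a)

Let $\tau_n\to\infty$, and let $\tau_n^2L_n\to L$ along a subsequence. Then also $G_n\to L$. So $L(\cdot,\eta)$ is tempered, and it reproduces test functions by Proposition 6.

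**The Pfaffian becomes a determinant.** In $r_n^{2k}\mathcal P_k[\varkappa;w]$, split each factor $r_n^2(\bar z_j-z_j)w(z_j)$ equally between the indices $z_j$ and $\bar z_j$. By (4.2), the entry indexed by $u\in\{z_j,\bar z_j\}$ and $u'\in\{z_l,\bar z_l\}$ then has modulus at most
$$\frac{|u-u'|}{2\sqrt{\operatorname{Im}z_j\operatorname{Im}z_l}}\sqrt{R_{n,1}(\zeta_j)R_{n,1}(\zeta_l)}.$$
Let the $\zeta_j$ lie in a fixed disc $D$. By (4.5), all entries are bounded, and those indexed by $(z_j,z_l)$ or $(\bar z_j,\bar z_l)$ are $O(1/\tau_n)$. If we replace the latter by zero, the Pfaffian becomes $\det[G_n(\zeta_j,\zeta_l)]\prod_j w_n(\zeta_j)$. Therefore
$$R_{n,k}\to\det[L(\zeta_j,\zeta_l)]\prod_je^{-|\zeta_j|^2}.$$
Hadamard's inequality also gives $R_{n,k}\le C^kk^{k/2}$ on $D^k$.

**The limit is square integrable.** Let $X$ be the number of rescaled points in $D$. Let $L_D\ge0$ be the operator with kernel $L$ on $L^2(D,e^{-|\zeta|^2}dA)$. For $0\le s<1$, dominated convergence gives
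$$\mathbb E(1-s)^X=\sum_k\frac{(-s)^k}{k!}\int_{D^k}R_{n,k}\longrightarrow\det(1-sL_D).$$
The left side is at least $(1-s)^{\mathbb EX}$, and $\mathbb EX$ is bounded. So the Fredholm determinant has no zero in $[0,1)$, which means $L_D\le1$.

Put $\psi=L(\cdot,\eta)|_D$. The Cauchy–Schwarz inequality for the positive kernel $L$ gives
$$\|\psi\|^4\le L(\eta,\eta)\langle L_D\psi,\psi\rangle\le L(\eta,\eta)\|\psi\|^2.$$
As $D$ is arbitrary, $L(\cdot,\eta)\in L^2(e^{-|\zeta|^2})$. Corollary 9 gives $L=K_\Omega$. ∎

## 6. Proof of Theorem 1(b)

Now $\tau_n=0$, and $h_n$ has real coefficients. Put $\kappa_n(\zeta,\eta)=\frac14(\zeta-\eta)L_n(\zeta,\bar\eta)$. This kernel is antisymmetric, and
$$R_{n,k}=\mathcal P_k[\kappa_n;w_n],\qquad G_n(\zeta,\eta)=(\bar\zeta-\zeta)\kappa_n(\zeta,\bar\eta).$$
Let $\kappa$ be a subsequential limit. We must show that $\kappa=\kappa_\Omega$.

The function $\kappa(\cdot,\eta)$ is tempered. By (4.5),
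$$|\kappa(\zeta,\eta)|\le\frac{C|\zeta-\eta|}{\langle\operatorname{Im}\zeta\rangle\langle\operatorname{Im}\eta\rangle}e^{(|\zeta|^2+|\eta|^2)/2}.\tag{6.1}$$
The class of test functions is preserved by $f(\zeta)\mapsto\overline{f(\bar\zeta)}$. So Proposition 6 gives, for every test function $f$,
$$\int(\bar\zeta-\zeta)\kappa(\zeta,\eta)f(\bar\zeta)e^{-|\zeta|^2}dA=f(\eta).\tag{6.2}$$
For the rapidly decaying integrands used below, integration by parts allows us to replace $\zeta f(\bar\zeta)$ by $f'(\bar\zeta)$.

We shall use the following observation. Suppose that $\Gamma$ is antisymmetric, and that all functions $\Gamma(\cdot,\eta)$ lie in a finite-dimensional space $W$. Then so do all functions $\Gamma(\zeta,\cdot)$. Hence $\Gamma\in\Lambda^2W$, the span of the kernels
$$(f\wedge g)(\zeta,\eta)=f(\zeta)g(\eta)-g(\zeta)f(\eta),\qquad f,g\in W.$$

### 6.1 The case $\Omega=\{x\in I\}$

Write $I=(a,b)$. Since $(\zeta-\partial_\zeta)\beta_t=\partial_t\beta_t$, equation (6.2) with $f=B\phi$ says that
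$$\partial_t\,\widehat{\kappa(\cdot,\eta)}=\beta_t(\eta)\quad\text{on }I.$$
By (1.2), $\kappa_\Omega(\cdot,\eta)=Bg$, where $g$ is bounded, is supported in $\bar I$, and solves the same equation.

Put $\Gamma=\kappa-\kappa_\Omega$ and $E=B1_I$. The transform of $\Gamma(\cdot,\eta)$ is a multiple of $1_I$ plus a distribution supported on $\partial I$. By Lemma 8,
$$\Gamma(\cdot,\eta)=\mathrm{const}\cdot E+\sum_{t\in\partial I}P_t\,\beta_t$$
with polynomials $P_t$.

On the imaginary axis, $\kappa(\cdot,\eta)$, $\kappa_\Omega(\cdot,\eta)$ and $E$ are $O(e^{y^2/2})$, by (6.1) and (3.1). Thus $\sum_tP_t(iy)e^{2ity}$ is bounded, and each $P_t$ is constant. It follows that
$$\Gamma=E\wedge f+\theta\,\beta_a\wedge\beta_b,\qquad f\in\operatorname{span}\{\beta_t:t\in\partial I\},$$
where the last term is absent unless $I$ is bounded.

If $I=\mathbb R$, this already gives $\Gamma=0$. Otherwise we determine $f$ and $\theta$ by matching with part (a).

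Write $R[\kappa](\zeta)=-2iy\,\kappa(\zeta,\bar\zeta)e^{-|\zeta|^2}$.

**Claim.** *For fixed $x$, both $R[\kappa](x+iy)$ and $R[\kappa_\Omega](x+iy)$ tend to $K_\Omega(x,x)e^{-x^2}$ as $y\to+\infty$.*

For $\kappa_\Omega$, formula (3.1) gives
$$R[\kappa_\Omega]=2c^2y\int_0^\infty\sin(2vy)\Phi(v)\,dv,$$
where $\Phi$ is the autocorrelation of $t\mapsto1_I(t)e^{-(x-t)^2}$. That function is integrable and of bounded variation, so $\Phi'\in L^1$. Integration by parts and the Riemann–Lebesgue lemma give the limit $c^2\Phi(0)=K_\Omega(x,x)e^{-x^2}$.

For $\kappa$, let $y_j\to\infty$. Choose increasing $n_j$ in our subsequence such that:

- $r_{n_j}y_j<1/j$;
- $|R_{n_j,1}-R[\kappa]|<1/j$ at $x+iy_j$;
- the symmetric difference of $S_{n_j}$ and $\Omega$ has area less than $1/j$ in $D(iy_j,j)$.

Since $\Omega$ is invariant under vertical translations, the centres $p_{n_j}+ir_{n_j}y_j$ satisfy (H2) with the same slab. Part (a) applies to them and proves the claim.

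Hence $R[\Gamma](x+iy)\to0$. Put $f_0=\beta_b-\beta_a$, where $\beta_{\pm\infty}=0$. Integration by parts in (3.1) gives
$$E(\zeta)=\frac{f_0(\zeta)}{2iy}+O\big(y^{-2}e^{|\zeta|^2/2}\big).$$
Therefore
$$R[\Gamma]=\theta R[\beta_a\wedge\beta_b]-\big(f_0(\zeta)f(\bar\zeta)+f(\zeta)f_0(\bar\zeta)\big)e^{-|\zeta|^2}+O(1/y).$$
When present, $R[\beta_a\wedge\beta_b]$ is a nonzero multiple of $y\sin(2(b-a)y)$. The second term is periodic in $y$. So $\theta=0$, and the second term vanishes identically. Setting $y=0$ gives $f_0(x)f(x)=0$ for all real $x$. Since $f_0\not\equiv0$, we get $f=0$, and so $\Gamma=0$.

### 6.2 The case $\Omega=\{|y|<T\}$

Apply Lemma 8 to $G(\xi)=\kappa(i\xi,\eta)$, with $I=(-T,T)$. Since $(\xi+\partial_\xi)\beta_t=2t\beta_t$, equation (6.2) with $f(\zeta)=B\phi(i\zeta)$ gives
$$-2it\,\hat G=\beta_t(i\eta)\quad\text{on }I.$$
The solution $\frac i2\,\mathrm{p.v.}\,1_I\beta_t(i\eta)/t$ corresponds to (1.3). Any other solution supported in $\bar I$ differs from it by a point mass at $0$ and a distribution supported on $\{\pm T\}$.

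Let $\tilde\kappa$ and $\tilde\kappa_\Omega$ be the kernels divided by $e^{(\zeta^2+\eta^2)/2}$. Put $\Gamma=\tilde\kappa-\tilde\kappa_\Omega$, $e_\pm(\zeta)=e^{\pm2iT\zeta}$, $\ell=\pi/T$ and $\eta=x'+iy'$. We have shown that
$$\Gamma(\cdot,\eta)=\mathrm{const}+P_+e_++P_-e_-$$
with polynomials $P_\pm$. For bounded $y$ and $y'$, (6.1) and the Dirichlet integral give
$$|\tilde\kappa|\le C|\zeta-\eta|,\qquad\tilde\kappa_\Omega=\sqrt{\pi/2}\,\operatorname{sgn}(x-x')+O\big(\langle x-x'\rangle^{-1}\big).\tag{6.3}$$
So $\deg P_\pm\le1$, and $\Gamma\in\Lambda^2\operatorname{span}\{1,e_\pm,\zeta e_\pm\}$.

Moreover, $\Gamma(\zeta+j\ell,\eta+j\ell)$ is a polynomial in $j\in\mathbb Z$. It is bounded by (6.3), hence constant. So the polynomial coefficients of the exponentials in $\Gamma$ depend only on $\zeta-\eta$. Thus
$$\Gamma=(\zeta-\eta)\Gamma_1+\Gamma_0,\qquad\Gamma_1\in\operatorname{span}\{e_\pm\}^{\otimes2},\quad\Gamma_0\in\operatorname{span}\{1,e_\pm\}^{\otimes2}.$$

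Let $R_1,R_2$ be the limiting correlation functions, and put $\mathsf m(\zeta)=-2iye^{-2y^2}$. Expanding the Pfaffian gives
$$R_2^{\rm c}:=R_2(\zeta,\eta)-R_1(\zeta)R_1(\eta)=\mathsf m(\zeta)\mathsf m(\eta)\,\mathcal W[\tilde\kappa],$$
where
$$\mathcal W[F]=F(\zeta,\bar\eta)F(\bar\zeta,\eta)-F(\zeta,\eta)F(\bar\zeta,\bar\eta).$$
For a constant $s$ we have $\mathcal W[s+F]=\mathcal W[F]+s\,\mathcal DF$, with
$$\mathcal DF=F(\zeta,\bar\eta)+F(\bar\zeta,\eta)-F(\zeta,\eta)-F(\bar\zeta,\bar\eta).$$

**Step 1: $\Gamma_1=0$.** By (6.3), locally uniformly in $(\zeta,\eta)$ as $j\to\pm\infty$,
$$\mathcal W[\tilde\kappa](\zeta+j\ell,\eta)=c_2j^2+c_1j+\sqrt{\pi/2}\;\ell\,|j|\,\mathcal D\Gamma_1+O(1),$$
where $c_1,c_2$ are functions of $(\zeta,\eta)$. By (4.4), $R_2^{\rm c}(\zeta+j\ell,\eta)$ is bounded in $L^1_{\rm loc}$, uniformly in $j$. Hence $c_2=0$. Adding the expansions for $j$ and $-j$ then gives $\mathcal D\Gamma_1=0$. The two functions $e_\pm(\zeta)-e_\pm(\bar\zeta)$ are linearly independent, so $\Gamma_1=0$.

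**Step 2: $\Gamma_0=0$.** We now have
$$\Gamma=\theta\sin2T(\zeta-\eta)+f(\zeta)-f(\eta),\qquad f\in\operatorname{span}\{e_\pm\}.$$
The function $\varrho(\zeta)=\mathsf m(\zeta)\Gamma(\zeta,\bar\zeta)=R[\kappa]-R[\kappa_\Omega]$ is real and $\ell$-periodic in $x$.

The kernel $\Gamma$ has rank less than four, so its $4\times4$ Pfaffians vanish. This means that $\mathsf m(\zeta)\mathsf m(\eta)\mathcal W[\Gamma]=-\varrho(\zeta)\varrho(\eta)$. Also,
$$\mathcal D\Gamma=4\theta\,\sin(2T(x-x'))\sinh(2Ty)\sinh(2Ty').$$
So for $0<y,y'<1$, with some bounded function $\Psi$,
$$R_2^{\rm c}=-\varrho(\zeta)\varrho(\eta)+\theta\,\Psi(y,y')\sin(2T|x-x'|)+O\big(\langle x-x'\rangle^{-1}\big).$$

Let $\Pi_j=(0,j\ell)\times(0,1)$. Variances of linear statistics are nonnegative, and this passes to the limit. Thus, for bounded real $\psi$,
$$0\le\int_{\Pi_j}\psi^2R_1+\iint_{\Pi_j^2}\psi(\zeta)\psi(\eta)R_2^{\rm c}.$$
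For $\psi=1$ the right side is $-j^2(\int_{\Pi_1}\varrho)^2+O(j\log j)$. Hence
$$0=\int_{\Pi_1}\varrho=2\theta\int_{\Pi_1}ye^{-2y^2}\sinh(4Ty),$$
so $\theta=0$. For $\psi=\varrho$ the right side is then $-j^2(\int_{\Pi_1}\varrho^2)^2+O(j\log j)$. So $\Gamma(\zeta,\bar\zeta)=0$ on $\Pi_1$, and $\Gamma=0$ by polarisation.

This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

Here $w_n=\rho(|\zeta|)e^{-V_n}$, and $|V_n|\le C|\zeta|^\lambda$ for $|\zeta|\le\delta' n^{1/\lambda}$, with some $\delta'>0$. So Lemma 10 applies to the rescaled points, with centre $0$, $\tilde w=w_n$ and $C_0$ large. With the notation of §4.1, it gives
$$\int_{D_r}y^2L_n(\zeta,\zeta)w_n\,dA\le Cr^\lambda\qquad(r\ge1).\tag{7.1}$$

Apply (2.1) on unit discs centred on a circle $|\zeta|=r\ge2$, and then use the maximum principle. This shows that $L_n$ is locally uniformly bounded. Define $\kappa_n$ as in §6, and let $\kappa=\sum_ja_j(\eta)\zeta^j$ be a subsequential limit.

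We have $|G_n(\zeta,\eta)|^2\le C_\eta\langle\zeta\rangle^2y^2L_n(\zeta,\zeta)$. By (7.1), Proposition 6 applies. Monomials are test functions, so
$$\int(\bar\zeta-\zeta)\kappa(\zeta,\eta)\bar\zeta^{\,j}w_\infty\,dA=\eta^j.$$
Integrating over the angle first gives
$$\mu_{j+1}a_{j+1}(\eta)-\mu_ja_{j-1}(\eta)=\eta^j\qquad(j\ge0,\ a_{-1}=0).\tag{7.2}$$

The difference of two formal power series solutions of (7.2) is determined by its coefficient of $\zeta^0$. It therefore has the form $g(\zeta)g_0(\eta)$, and such a series is antisymmetric only if it is zero. So (7.2) has at most one antisymmetric solution.

The partial sum of (1.5) over $l<N$ is the kernel $\varkappa$ for the fixed radial weight $w_\infty$ [AEP, Corollary 3.3]. By (4.1), it satisfies (7.2) for $j<2N$. Thus (1.5) is an antisymmetric solution of (7.2), and it must be the Taylor series of every limit $\kappa$. Since $R_{n,k}=\mathcal P_k[\kappa_n;w_n]$, the theorem follows. ∎
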